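# Exceptional zeros in analytic rank one over totally real fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the leading term formula of Mazur, Tate and Teitelbaum in analytic rank one for modular elliptic curves over totally real fields. The prime $p$ is odd, and the curve is ordinary above $p$ with at least one place of multiplicative reduction there. There is no condition on the degree of the field, on the number of exceptional zeros, or on the reduction away from $p$. The main step is a Gross–Zagier formula for the improved $p$-adic $L$-function at an inert prime. We obtain it by comparing intersections of modular symbols with heights on a Shimura curve having $p$-adic uniformization. Auxiliary ramification then separates the exceptional primes from one another.

## 1. Introduction

Each prime of split multiplicative reduction above $p$ forces a zero of the $p$-adic $L$-function of an elliptic curve. If there are $e$ such primes and the complex $L$-function has a simple zero, the derivative of order $e+1$ should be a regulator formed from a rational point and the $e$ Tate periods.

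The $p$-adic Gross–Zagier formula does not reach this derivative, since it computes a first derivative and excludes exceptional characters. Over $\mathbb Q$ the missing information comes from Beilinson–Kato classes, which are not available over a general totally real field. There is also an obstruction coming from signs. If the degree is even and the conductor is supported above $p$, every Shimura curve parametrizing the elliptic curve is ramified above $p$. Heegner points then exist only for CM fields in which some multiplicative prime above $p$ is nonsplit.

We work with a Shimura curve of exactly this kind. Its local height at the ramified prime is a theta function of a Schottky group. The logarithm of the same function appears when we differentiate the improved $p$-adic $L$-function.

### 1.1. The leading term formula

Let $F$ be totally real of degree $d$, let $p$ be an odd prime, and fix $\mathbb C\simeq\overline{\mathbb Q}_p$. Let $E/F$ be a modular elliptic curve, with conductor $\mathfrak N$, root number $\varepsilon(E)$ and automorphic representation $\pi$. We assume that $E$ has good ordinary or multiplicative reduction at every $v\mid p$, with unit root $\alpha_v$. Let $S$ be the set of split multiplicative primes above $p$, put $e=|S|$, and write $q_{\mathfrak p}$ for the Tate period at $\mathfrak p\in S$.

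Let $\Gamma$ be the Galois group of the compositum of the $\mathbb Z_p$-extensions of $F$. The $p$-adic $L$-function is the bounded measure on $\Gamma$ whose value at a finite-order character $\chi$ is $\prod_{v\mid p}e_v(\chi)\,L(E,\chi,1)/\Omega$. Here $\Omega$ is a period and

$$
e_v(\chi)=\begin{cases}
(1-\alpha_v^{-1}\chi(\varpi_v)^{-1})(1-\alpha_v^{-1}\chi(\varpi_v))&\text{$v$ good, $\chi_v$ unramified},\\
1-\alpha_v^{-1}\chi(\varpi_v)^{-1}&\text{$v$ multiplicative, $\chi_v$ unramified},\\
\alpha_v^{-c}\,\mathfrak g(\chi_v)&\text{$\chi_v$ of conductor $v^c\neq1$},
\end{cases}
$$

where $\mathfrak g$ is the Gauss sum. Put $e^+=\prod_{v\mid p,\,v\notin S}e_v(1)$. Substituting $\chi=\exp\lambda$ gives a power series $L_p(E,\lambda)$ on $W_0=\operatorname{Hom}(\Gamma,\mathbb Q_p)$.

For $P\in E(F)$, let $\hat h(P)$ be the Néron–Tate height over $F$ and $h_\lambda(P)$ the canonical $p$-adic height. Let $u_{\mathfrak p}\in\mathcal O_{\mathfrak p}^\times\otimes\mathbb Q$ be the Tate parameter of $P$. The extended regulator is the polynomial

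$$
\operatorname{Reg}_\lambda(P)=\prod_{\mathfrak p\in S}\ell_{\mathfrak p}(\lambda)\cdot\Big(h_\lambda(P)-\sum_{\mathfrak p\in S}\frac{\lambda_{\mathfrak p}(u_{\mathfrak p})^2}{\lambda_{\mathfrak p}(q_{\mathfrak p})}\Big),
\qquad
\ell_{\mathfrak p}(\lambda)=\frac{\lambda_{\mathfrak p}(q_{\mathfrak p})}{\operatorname{ord}q_{\mathfrak p}}.
$$

It is the determinant of the extended height pairing on $P$ and the $q_{\mathfrak p}$, divided by $\prod\operatorname{ord}q_{\mathfrak p}$.

**Theorem A.** *Suppose that $E$ has multiplicative reduction at some prime above $p$ and that $\varepsilon(E)=-1$. Then $L_p(E,\lambda)$ vanishes to order at least $e+1$. If $L'(E,1)=0$, its term of degree $e+1$ is zero. If $L'(E,1)\ne0$, this term is*

$$
e^+\,\frac{L'(E,1)}{\Omega\,\hat h(P)}\,\operatorname{Reg}_\lambda(P),
$$

*where $P\in E(F)$ is any point of infinite order.*

We use throughout the following theorem [Zha01, Theorem A]. If a modular elliptic curve over $F$ has a multiplicative prime and analytic rank at most one, then its rank equals its analytic rank and its Tate–Shafarevich group is finite.

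Theorem A is the rank one case of the leading term conjecture of [MTT], in the form stated over number fields in [Dis20]. As in that formulation, the rational factor is the one given by the complex $L$-function. We do not prove that the regulator is nonzero, and we do not need the $\ell_{\mathfrak p}(\lambda)$ to be nonzero.

**Corollary B.** *Suppose that $E$ has multiplicative reduction at some prime above $p$, and that $L_p(E,\lambda)$ vanishes to order exactly $e+1$. Then $E$ has analytic rank one, $E(F)$ has rank one, and the Tate–Shafarevich group is finite.*

### 1.2. The derivative of the improved function

Fix $\mathfrak p\in S$, and let $s$ be a weight variable at $\mathfrak p$. Along the locus where the ramification of $\chi$ cancels that of the weight, the two-variable $p$-adic $L$-function is an Euler factor times an improved function $\mathcal L^\flat$. After a base change, we construct a normalization $\mathcal L^\sharp(s,\lambda)$ of the two-variable function for which

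$$
\mathcal L^\flat=c\,h_\lambda(P)\,s+O(s^2),\qquad
\mathcal L^\sharp(s,0)=c\,\frac{\lambda_{\mathfrak p}(u_{\mathfrak p})^2}{\operatorname{ord}q_{\mathfrak p}}\,s^2+O(s^3),
$$

with the same explicit constant $c$; see Proposition 6.1. Together with the functional equation, these identities determine the quadratic term of $\mathcal L^\sharp(0,\lambda)$.

To pass to several primes, we embed $W_0$ in a space $W$ of limits of characters with auxiliary tame ramification. On $W$ the local components $\lambda_{\mathfrak p}$ are independent variables. The leading term is then determined by its restrictions to subspaces on which only one of them is ramified.

### 1.3. Connection with other works

In rank zero, the exceptional zero formula is due to Greenberg–Stevens [GS] over $\mathbb Q$, and to Mok, Spieß and Barrera–Dimitrov–Jorza over totally real fields [Mok09, Spi, BDJ]. We borrow from [GS] the joint use of the improved function and the functional equation. The nonexceptional rank one formula rests on the work of Perrin-Riou and Disegni [PR, Dis17, Dis23], whose norm argument we use at split places.

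For $F=\mathbb Q$, Venerucci [Ven] proved the exceptional rank one formula and the formula for the improved function up to rational factors, assuming that $p\ge5$ and that $E[p]$ is irreducible. Disegni [Dis20] determined the constant when $p\geq5$ and there is a second multiplicative prime. Our formula for $\mathcal L^\sharp(s,0)$ is a version of the theorem of Bertolini–Darmon [BD], extended in part to totally real fields by Mok [Mok11].

Our comparison is a form of Jacquet's relative trace formula [Jac], differentiated as in [GZ, Zha12]. A $p$-adic relative trace formula at split primes appears in [DZ]. Daas [Daa] computed CM values of $p$-adic theta functions from first-order deformations. For the relation of such functions with local heights, see [Wer, BH].

The auxiliary primes are of the kind used in [KN], and the limit along an ultrafilter follows [Sch]. Deducing an order of vanishing from independent local subgroups is familiar from Gross's refined class number formula; see [Dar].

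### 1.4. Organization of the paper

Section 2 constructs $W$ and extends the height to it. Section 3 defines the $p$-adic $L$-functions and finds the shape of their leading terms. Section 4 expands an intersection number of two modular symbols, and Section 5 interprets the result on a Shimura curve. Section 6 proves Theorem A.

## 2. Auxiliary characters and heights

In this section we enlarge $W_0$ so that finitely many local components can be prescribed. Fix a finite Galois extension $M/F$. Fix also a finite set $\Sigma$ of finite places of $F$, containing those which divide $p\mathfrak N$ or ramify in $M$, and large enough that every intermediate field has trivial $\Sigma$-class group. Both will be specified in Section 6.

### 2.1. Characters with prescribed local components

**Lemma 2.1.** *For large $n$ there are sets $Q_n$ of primes of $F$ outside $\Sigma$, of bounded cardinality, with the following properties.*

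1. *Each $\mathfrak q\in Q_n$ splits completely in $M$ and satisfies $\mathrm N\mathfrak q\equiv1\pmod{p^n}$. The valuation of $a_{\mathfrak q}(E)-2$ is bounded independently of $n$.*
2. *Let $F\subset L\subset M$, and let $\varphi:\prod_{v\mid\Sigma}L_v^\times\to\mathbb Z_p$ be a continuous homomorphism. Then $[M:L]\varphi\bmod p^n$ extends to a character of $\mathbb A_L^\times/L^\times$ unramified outside $\Sigma\cup Q_n$.*

*Proof.* Let $b_1,\dots,b_r$ be a basis of $\mathcal O_{M,\Sigma}^\times$ modulo torsion. Since $p$ is odd, $M^\times\otimes\mathbb Q_p/\mathbb Z_p$ injects into the corresponding group for $M(\mu_{p^\infty})$. Kummer theory therefore gives elements $\sigma_1,\dots,\sigma_r$ of the absolute Galois group of $M(\mu_{p^\infty})$ which are dual to the $b_i$.

The second derived subgroup of $G_M$ acts trivially on the Kummer extension. Since $E$ has no complex multiplication, Serre's open image theorem shows that its image in $\mathrm{SL}(T_pE)$ is open. Multiplying $\sigma_i$ by an element of this subgroup, we may assume that $\operatorname{tr}(\sigma_i\mid T_pE)\ne2$.

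Choose primes $\mathfrak Q_i$ of $M$, of degree one and distinct residue characteristics, whose Frobenius agrees with $\sigma_i$ on $E[p^n]$ and on the $p^n$-th roots of $\mathcal O_{M,\Sigma}^\times$. The primes below them satisfy (1).

The restriction of $[M:L]\varphi$ to $\mathcal O_{L,\Sigma}^\times$ extends to $\mathcal O_{M,\Sigma}^\times$ through the norm. Modulo $p^n$, it is thus a combination $\psi$ of the power residue symbols at the $\mathfrak Q_i$. Take $[M:L]\varphi$ at $\Sigma$, take $-\psi$ on the units above $Q_n$, and take zero on the remaining units. This character kills $\mathcal O_{L,\Sigma}^\times$, and so defines an idele class character. ∎

Fix a nonprincipal ultrafilter on the indices $n$. Let $\Gamma_n$ be the maximal pro-$p$ quotient of the ray class group of $F$ modulo $p^\infty\prod_{\mathfrak q\in Q_n}\mathfrak q$. These groups have a bounded number of generators.

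**Definition 2.2.** Let $\Gamma_\infty$ be the inverse limit over $j$ of the ultraproducts of the finite groups $\Gamma_n/p^j$. Put $W=\operatorname{Hom}(\Gamma_\infty,\mathbb Q_p)\supset W_0$, and

$$e_Q=\lim_n\prod_{\mathfrak q\in Q_n}(a_{\mathfrak q}-2)\ne0.$$

An integral $\lambda\in W$ is represented modulo $p^j$ by characters of $\Gamma_n$, for $n$ in a set of the ultrafilter. We always compute with such a representative and then pass to the limit. By Lemma 2.1, the map

$$W\longrightarrow\bigoplus_{v\in\Sigma}\operatorname{Hom}(F_v^\times,\mathbb Q_p)\tag{2.1}$$

is surjective. The same construction applies to every intermediate field, compatibly with norms.

### 2.2. The height pairing

Let $P\in E(F)$ be the class of a divisor $D_0$ of degree zero. Let $\mathcal E$ be the associated extension of $E$ by $\mathbb G_m$. Its points are the degree zero divisors prime to $D_0$, modulo the $\operatorname{div}(f)$ with $f(D_0)=1$. In general $\operatorname{div}(f)$ corresponds to $f(D_0)\in\mathbb G_m$.

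Replace $P$ by a multiple which lies in the identity component everywhere and in the formal group above $p$. By Lemma 2.1(1), we may also assume that $P$ is zero in the $p$-adic completion of $E(F_v)$ for every $v\nmid p$ in $\Sigma\cup\bigcup_nQ_n$.

For a finite extension $L/F_v$, we use the canonical splitting $\sigma_L$ of $\mathcal E(L)$, with values in the $p$-adic completion of $L^\times$; see [MT].

- For $v\nmid p$ in $\Sigma\cup Q_n$, it is defined on all of $\mathcal E(L)$, by Kummer theory and the unique Galois splitting of $T_p\mathcal E$.
- For $v\mid p$, it is defined above the formal group of $E$, by the splitting of the formal biextension.

These maps commute with inclusions and norms. At a place of good reduction, $\sigma_L$ takes unit values on $\mathcal E(\mathcal O_L)$. This determines its valuation, which is all we need at the remaining places.

For $\lambda\in W$ and $g\in\mathcal E(F)$ above $P$, put

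$$h_\lambda(P)=\sum_v\lambda_v(\sigma_{F_v}(g)).$$

This is independent of $g$, linear in $\lambda$ and quadratic in $P$. On $W_0$ it is the canonical height. Thus $\operatorname{Reg}_\lambda(P)$ is defined on all of $W$.

## 3. Modular symbols and improved $p$-adic $L$-functions

We describe the $p$-adic $L$-functions through cycles attached to local test functions. The same test functions will define CM divisors in Section 5.

### 3.1. The cycles

Let $G=\mathrm{PGL}_2$, let $A=\{\operatorname{diag}(a,1)\}$, and put $w=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Consider

$$Y=G(F)\backslash(\mathbb C\smallsetminus\mathbb R)^d\times G(\mathbb A_f)/U,$$

with Borel–Serre compactification $\overline Y$. At a level which is not neat, we pull back to a neat level and divide by the index. Orient $\mathcal C=(i\mathbb R^\times)^d$ so that each half-line runs from $0$ to $\infty$.

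Let $\chi$ be a character of $\Gamma_n$. Let $x$ be a function on $G(\mathbb A_f)/U$, compactly supported modulo $A(\mathbb A_f)$, with $x(ag)=\chi(a)x(g)$. It defines a locally finite cycle

$$\sum_{g\in A(F)\backslash G(\mathbb A_f)/U}x(g)\,[\mathcal C\times g].$$

If $\partial$ is a union of boundary components containing the boundary of this cycle, we can evaluate it on $\Phi\in H^d(\overline Y,\partial)$. Write $x(\Phi)$ for the result. We always project cohomology to the part fixed by the complex conjugations.

We use two local functions. The function $x_v^\circ$ is supported on $A_vU_v$ and has value $1$ at the identity. The function $x_v^{(N)}$ is supported on $A_v\gamma_NU_v$ and has value $1$ at $\gamma_N=\left(\begin{smallmatrix}\varpi_v^N&1\\0&1\end{smallmatrix}\right)$. At level $U_0(\mathfrak N)$, and for large $N$, put

$$
x_v=\begin{cases}
\alpha_v^{-N}\big(x_v^{(N)}-\alpha_v^{-1}\mathrm Nv\cdot x_v^{(N-1)}\big)&v\mid p\text{ good},\\
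\alpha_v^{-N}x_v^{(N)}&v\mid p\text{ multiplicative},\\
x_v^{(1)}&v\in Q_n,\\
x_v^\circ&\text{otherwise}.
\end{cases}\tag{3.1}
$$

For $\mathfrak q\in Q_n$, let $e_{\mathfrak q}(\chi)$ be $a_{\mathfrak q}-\chi(\varpi_{\mathfrak q})-\chi(\varpi_{\mathfrak q})^{-1}$ if $\chi_{\mathfrak q}$ is unramified, and $\mathfrak g(\chi_{\mathfrak q})$ otherwise.

**Lemma 3.1.** *Let $\Phi_E$ be the class of the newform, normalized by $\Omega$, and let $\mathfrak d$ be a differental idele. For $\chi$ of finite order,*

$$x(\Phi_E)=\chi(\mathfrak d)^{-1}\prod_{v\mid p\text{ or }v\in Q_n}e_v(\chi)\cdot\frac{L(E,\chi,1)}{\Omega}.$$

*If $\chi_v$ is unramified, replacing $x_v$ by $x_v^\circ$ removes the factor $e_v(\chi)$.*

*Proof.* The period unfolds to a product of local zeta integrals. Use the Kirillov model for an additive character $\psi$ of conductor $\mathcal O_v$. The function $x_v$ replaces the new vector $W^\circ(y)$ by

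$$(\alpha_v/\mathrm Nv)^{\operatorname{ord}y}\int_{\mathcal O_v^\times}\chi(b)\psi(by)\,db\quad\text{or}\quad W^\circ(\varpi_vy)\sum_{b\in(\mathcal O/v)^\times}\chi(b)\psi(by),$$

according as $v\mid p$ or $v\in Q_n$. Integrating against $\chi(y)\,d^\times y$ gives $e_v(\chi)$ times the local $L$-factor. ∎

Evaluating at $\chi=\exp\lambda$ over Artinian rings and passing to the limit gives a power series $\mathcal L(\lambda)$ on $W$. By Lemma 3.1,

$$\mathcal L(\lambda)=(e_Q+O(\lambda))\,L_p(E,\lambda)\qquad(\lambda\in W_0).\tag{3.2}$$

We have $w\gamma_N=\gamma_N\left(\begin{smallmatrix}-1&0\\ \varpi^N&1\end{smallmatrix}\right)$. All our functions consequently satisfy

$$x_{v,\chi}(wg\rho_v)=\chi(\mathfrak c_v)\,x_{v,\chi^{-1}}(g).\tag{3.3}$$

If $x_v=x_v^\circ$, then $\rho_v$ is the Atkin–Lehner element and $\mathfrak c_v$ generates $\mathfrak N_v$. Otherwise both are $1$. The eigenvalue of the Atkin–Lehner element on the newform is the local root number $\varepsilon_v$, and $\varepsilon(E)=(-1)^d\prod_{v\nmid\infty}\varepsilon_v$.

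### 3.2. Variation of the weight

Fix $\mathfrak p\in S$, with uniformizer $\varpi$. Let $\kappa$ be a character of $F_{\mathfrak p}^\times$ with values in a finite ring, trivial on $\pm(1+\mathfrak p^N)$. Let $Y_N$ have level $U_0(\mathfrak p^N)$ at $\mathfrak p$. We use the local system whose sections transform by $\kappa(a/d)$ under $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in U_0(\mathfrak p^N)$, and the operator

$$(\mathbf U\Phi)(g)=\kappa(\varpi)^{-1}\sum_{b\bmod\mathfrak p}\Phi\left(g\left(\begin{smallmatrix}\varpi&b\\0&1\end{smallmatrix}\right)\right).$$

Cycles are now given by functions transforming by $\kappa(a/d)^{-1}$. Put $x_{\mathfrak p}=\kappa(\varpi)^{-N}x_{\mathfrak p}^{(N)}$, which still satisfies (3.3). When $\kappa\chi_{\mathfrak p}$ is unramified, we also have the *improved* function $x_{\mathfrak p}^\flat=x_{\mathfrak p}^\circ$.

We need Hida theory only over $\Lambda=\mathbb Z_p[s]/(s^3)$. The level away from $\mathfrak p$ is $U_0(\mathfrak N)$, except possibly at one good place $v_0\nmid p$. The set $\partial$ is either the whole boundary or a part defined by a condition at $v_0$.

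**Proposition 3.2.** *Let $\mu\in\operatorname{Hom}(F_{\mathfrak p}^\times,\mathbb Q_p)$ satisfy $\mu(q_{\mathfrak p})=0$. After multiplying $\mu$ by a power of $p$, there is a character $\kappa:F_{\mathfrak p}^\times\to\Lambda^\times$, equal to $\exp(s\mu)$ on units and to $1+s\mu$ modulo $s^2$, with the following properties.*

1. *There are Hecke modules $\mathbf H,\mathbf H'$, finite over $\Lambda$, and exact sequences*
$$0\to\mathbf H/p^j\to H^d(\overline Y_N,\partial;\Lambda/p^j)^{\mathrm{ord}}\to\mathbf H'[p^j]\to0\qquad(N\gg j).$$
2. *The generalized $\pi$-eigenspace $\mathbf H_\pi\subset\mathbf H[1/p]$ is free over $\Lambda[1/p]$, and reduces modulo $s$ to the classical $\pi$-eigenspace.*
3. *On $\mathbf H_\pi$ we have $\mathbf U=1$, and the Atkin–Lehner involutions at $v\mid\mathfrak N$, $v\ne\mathfrak p$, act by $\varepsilon_v$.*

*Proof.* Begin with $\kappa=\exp(s\mu)$. The first two assertions are Hida's control theorem, together with the fact that $\pi$ contributes only in degree $d$; see [Hid] and [BDJ, §2].

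At level $\mathfrak N$, the module $\mathbf H_\pi$ has rank one. Thus $\mathbf U$ acts by a scalar congruent to $1$ modulo $s$. After rescaling $s$, we absorb this scalar into $\kappa(\varpi)$. At deeper level, Nakayama's lemma and the irreducibility of $\pi_{v_0}$ show that $\mathbf H_\pi$ lies in the span of the translates of this line. An involution which is scalar modulo $s$ is scalar, so (3) follows.

Write the resulting character as $1+s\mu'$ modulo $s^2$. The formula of Greenberg–Stevens gives $\mu'(q_{\mathfrak p})=0$; see [GR] for Hilbert modular forms. Indeed, the local Galois representation of the first-order family lifts the Kummer class of $q_{\mathfrak p}$, and the obstruction to such a lift is $2\mu'\cup q_{\mathfrak p}$, up to sign. Since $\mu'=\mu$ on units, we get $\mu'=\mu$. ∎

For $\Phi\in\mathbf H_\pi$, let $\mathcal L(\Phi;s,\lambda)$ and $\mathcal L^\flat(\Phi;s,\lambda)$ be the limits of the evaluations formed with $x_{\mathfrak p}$ and $x^\flat_{\mathfrak p}$. Away from $\mathfrak p$ we allow any fixed choice of functions satisfying (3.3).

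**Lemma 3.3.** *If $\chi=\exp\lambda$ and $\kappa\chi_{\mathfrak p}$ is unramified, then*

$$\mathcal L(\Phi;s,\lambda)=\big(1-(\kappa\chi)(\varpi)^{-1}\big)\,\mathcal L^\flat(\Phi;s,\lambda).$$

*In general, $\mathcal L(\Phi;s,\lambda)=\pm\chi(\mathfrak c)\mathcal L(\Phi;s,-\lambda)$. The sign is $(-1)^d\prod\varepsilon_v$, taken over the $v\ne\mathfrak p$ with $x_v=x_v^\circ$.*

*Proof.* Write $\mathbf U^N$ as a sum over the matrices $\left(\begin{smallmatrix}\varpi^N&b\\0&1\end{smallmatrix}\right)$ with $b\bmod\mathfrak p^N$. Separating the units $b$ gives

$$x^\flat(\mathbf U^N\Phi)=x(\Phi)+(\kappa\chi)(\varpi)^{-1}x^\flat(\mathbf U^{N-1}\Phi),$$

which proves the first identity. For the second, translate the cycle by $w\in G(F)$. This multiplies the orientation of $\mathcal C$ by $(-1)^d$, and (3.3) applies. ∎

### 3.3. The shape of the leading term

**Proposition 3.4.** *The series $\mathcal L$ vanishes to order at least $e$. Its term of degree $e$ is*

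$$e_Qe^+\frac{L(E,1)}{\Omega}\prod_{\mathfrak p\in S}\ell_{\mathfrak p}.$$

*Its term of degree $e+1$ has the form*

$$\prod_{\mathfrak p\in S}\ell_{\mathfrak p}\cdot\Big(H+\sum_{\mathfrak p\in S}\frac{C_{\mathfrak p}}{\ell_{\mathfrak p}}\Big),\tag{3.4}$$

*where $H$ is linear on $W$ and $C_{\mathfrak p}$ is a quadratic form in $\lambda_{\mathfrak p}|_{\mathcal O_{\mathfrak p}^\times}$.*

*Proof.* Write $\lambda_{\mathfrak p}=\ell_{\mathfrak p}(\lambda)\operatorname{ord}+\lambda_{\mathfrak p}^0$, so that $\lambda^0_{\mathfrak p}(q_{\mathfrak p})=0$. By (2.1), the $\ell_{\mathfrak p}$ and the coordinates of the $\lambda_{\mathfrak p}^0$ form part of a coordinate system on $W$.

Fix $\mathfrak p$ and $\mu$, and lift $\Phi_E$ to $\Phi\in\mathbf H_\pi$. By Lemma 3.3, the series $\mathcal L(\Phi;s,\lambda)$ vanishes modulo $s^2$ when $\lambda_{\mathfrak p}=\pm s\mu$, with the other coordinates arbitrary. Taking the constant term and the difference of these two identities, we find that $\mathcal L$ and $\partial_\mu\mathcal L$ vanish on $\{\lambda_{\mathfrak p}=0\}$.

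This holds for every $\mu$. Hence each monomial of $\mathcal L$ is divisible by $\ell_{\mathfrak p}$ or has degree at least two in $\lambda_{\mathfrak p}^0$. Applying this for all $\mathfrak p\in S$ gives the stated shapes.

To find the constant in degree $e$, restrict to $\lambda$ unramified at $S$. By Lemma 3.1, $\mathcal L$ is then $\prod_{\mathfrak p\in S}(1-\exp(-\ell_{\mathfrak p}))$ times the series formed with $x^\circ_{\mathfrak p}$ at every $\mathfrak p\in S$. The constant term of that series is $e_Qe^+L(E,1)/\Omega$. ∎

## 4. The intersection pairing

In this section and the next, we assume that $d$ is even, that every multiplicative prime above $p$ is split, and that $\varepsilon(E)=-1$. We fix $\mathfrak p\in S$. A second modular symbol gives a class in $\mathbf H_\pi$ on which our cycles can be evaluated by counting intersections.

### 4.1. The test data

We use the theorem of Friedberg–Hoffstein [FH, Theorem B]. If local conditions at finitely many places, including those dividing $\mathfrak N\infty$, force the twisted root number to be $+1$, then infinitely many quadratic characters satisfying them have nonzero twisted central value.

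Choose a totally imaginary quadratic extension $K/F$, with character $\eta$, in which $\mathfrak p$ is inert and all other primes dividing $2p\mathfrak N$ split. Then $\varepsilon(E/K)=(-1)^{d+1}=-1$. We may therefore assume that $L(E,\eta,1)\ne0$, and that $K/F$ ramifies at some finite place.

Choose also a split place $v_0\nmid p\mathfrak N$. We call $v_0$ and the finite places ramified in $K$ *special*, and assume that they belong to $\Sigma$. Put

$$W^\sharp=\{\lambda\in W:\ \lambda_v=0\text{ for $v$ special and for }v\in S\smallsetminus\{\mathfrak p\}\}.$$

At $v_0$, take a torsion-free principal congruence subgroup $U_{v_0}$ and a coset $g_0U_{v_0}$ consisting of matrices with no zero entry. Let $x_{v_0}$ and $y_{v_0}$ be the characteristic functions of $A\{1,w\}U_{v_0}$ and $A\{1,w\}g_0U_{v_0}$.

The representation $\pi_{v_0}$ has a unique $A$-invariant functional $l$ up to scalars, and $l$ is $w$-invariant. Replacing spherical data by $(x_{v_0},y_{v_0})$ therefore multiplies any invariant pairing of two toric periods on $\pi$ by a purely local constant $\beta$. This constant is a nonzero multiple of $l(\pi(\mathbf 1_{g_0U_{v_0}})l)$.

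We may assume $\beta\ne0$. Indeed, $\pi_{v_0}$ is a tempered principal series, so $l$ is integration over $\mathbb P^1$ against an integrable function. By Fubini's theorem, the nonzero distribution $f\mapsto l(\pi(f)l)$ is a locally integrable function. It cannot be supported on the matrices having a zero entry.

At $\mathfrak p$, for $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$, define

$$y_{\mathfrak p}(g)=\eta(a/c)\,\kappa(ac/\det g)\quad\text{if }b/a\in\mathcal O_{\mathfrak p}\text{ and }\operatorname{ord}(\det g/ac)=0,\tag{4.1}$$

and $y_{\mathfrak p}(g)=0$ otherwise. The remaining functions are as follows, with $y_v$ formed using $\eta$ in place of $\chi$.

| $v$ | $x_v$ | $y_v$ |
|---|---|---|
| ramified in $K$ | $x_v^\circ$ | $x_v^{(1)}$ |
| in $Q_n$, or good above $p$ | as in (3.1) | $x_v^\circ$ |
| any other $v\neq\mathfrak p,v_0$ | $x_v^\circ$ | $x_v^\circ$ |

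Since $\eta$ is totally odd, $y$ defines a cycle when every half-line of $\mathcal C$ is oriented upwards.

Let $\partial$ consist of the boundary components represented at $v_0$ by $\{1,w\}U_{v_0}$. The cycle $x$ has its boundary in $\partial$, while the closure of the cycle $y$ does not meet $\partial$. Poincaré–Lefschetz duality gives a class $[y]\in H^d(\overline Y_N,\partial;\Lambda/p^j)$.

The choice at $v_0$ also ensures that only double cosets $A(F)\gamma A(F)$ without zero entries contribute to the intersection. They have trivial stabilizers and representatives

$$\gamma_\xi=\begin{pmatrix}\xi&\xi-1\\1&1\end{pmatrix},\qquad\xi\in F\smallsetminus\{0,1\}.$$

At a real place, $\mathcal C$ meets $\gamma_\xi\mathcal C$ exactly when $0<\xi<1$. There are then two transverse points, both of sign $-1$. We use the product of these local signs and divide $[y]$ by $(-2)^d$, so that

$$x([y])=\sum_{0\ll\xi\ll1}\ \prod_vO_v(\xi,\chi),\qquad O_v(\xi,\chi)=\sum_{g\in G(F_v)/U_v}x_v(g)\,y_v(\gamma_\xi^{-1}g).\tag{4.2}$$

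### 4.2. The spectral expansion

Let $B$ be the totally definite quaternion algebra over $F$ which is split at all finite places. Hecke eigenvalues at split primes distinguish $\pi$ from every other eigensystem except $\pi\otimes\eta$. The latter does not occur at our level, because it is ramified where $K$ is.

We can therefore choose an integral polynomial $t$ in the Hecke operators at good split primes not dividing $pv_0$, with $t(\pi)\ne0$, such that:

- $t$ kills every other eigensystem in $H^d(\overline Y_1,\partial;\mathbb Q)$, and among the forms of the same level on $B^\times/F^\times$;
- $t$ kills the torsion of $\mathbf H$ and $\mathbf H'$, and maps $\mathbf H[1/p]$ into $\mathbf H_\pi$.

For each $j$, take $N$ large, and take $m$ so large and divisible that $\mathbf U^m$ is the ordinary projector modulo $p^j$. By Proposition 3.2, the class $t^4\mathbf U^m[y]$ lifts to an element of $\mathbf H$ which is fixed by $\mathbf U$ and maps into $\mathbf H_\pi$. By compactness, these lifts have a limit point $\Phi^\sharp$ as $j\to\infty$. Put

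$$\mathcal L^\sharp(s,\lambda)=\mathcal L(\Phi^\sharp;s,\lambda),\qquad\lambda\in W^\sharp.$$

Let $\phi$ be the newform of $\pi$ and $(\phi,\phi)$ its Petersson norm modulo the centre, normalized as in [CST, §1.2]. Put

$$c_K=\frac{|D_K|^{1/2}}{(8\pi^2)^d(\phi,\phi)},\qquad c^\sharp=-2\,t(\pi)^4\beta\,c_K\,L(E,\eta,1)\,\Omega\ne0.$$

**Proposition 4.1.** *On $W^\sharp$ we have $\mathcal L^\sharp(0,\lambda)=c^\sharp(\ell_{\mathfrak p}H+C_{\mathfrak p})+O(\lambda^3)$.*

*Proof.* Modulo $s$, the function $y$ has Iwahori level at $\mathfrak p$ and $\Phi^\sharp$ is the classical class $t^4[y]$. We compute its value on $x$ for $\chi$ of finite order. Apart from the factor $t(\pi)^4\beta$, we may use spherical data at $v_0$ and project to $\pi$.

Let $\omega$ be the holomorphic $d$-form attached to $\phi$. Unfolding gives

$$x(\omega)=(i/2\pi)^d|D_F|^{1/2}\,\Omega\,x(\Phi_E),\qquad y(\omega)=-2\,(2\pi)^{-d}|D_K/D_F|^{1/2}L(E,\eta,1).$$

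In the second formula we use that the global Gauss sum of $\eta$ is $(-i)^d\,\mathrm N(D_{K/F})^{1/2}$. The factor $-2$ arises because $y_{\mathfrak p}$ is the Atkin–Lehner translate of $x_{\mathfrak p}^{(1)}$ formed with $\eta$, and $\varepsilon_{\mathfrak p}e_{\mathfrak p}(\eta)=-2$.

Riemann's bilinear relation, applied at each real place, shows that the $\pi$-part of the intersection number is $i^dx(\omega)y(\omega)/(\phi,\phi)$. Dividing by $(-2)^d$ gives $x(t^4[y])=c^\sharp x(\Phi_E)$.

Here $x$ is formed with $x_v^\circ$ at $S\smallsetminus\{\mathfrak p\}$. To find $x(\Phi_E)$, restrict $\mathcal L$ to characters unramified at these primes, divide by their factors $1-\exp(-\ell_v)$, and then set $\lambda_v=0$. Since $L(E,1)=0$, Proposition 3.4 gives the result. ∎

### 4.3. The geometric expansion

The operator $t$ is self-adjoint, so we now include a factor $t^2$ in each of $x$ and $y$. They become finite sums of pure tensors, and we extend (4.2) by linearity.

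**Lemma 4.2.** *The local sums of $\mathbf U^my_{\mathfrak p}$ against $x^\flat_{\mathfrak p}$, and against $x_{\mathfrak p}$ with $\chi=1$, are respectively*

$$(\kappa\chi)(\varpi)^{-m}\,\mathbf 1_{\operatorname{ord}\xi\ge-m}\qquad\text{and}\qquad\kappa(\xi)\,\mathbf 1_{\operatorname{ord}\xi=-N-m}.$$

*Proof.* At most one term in the sum defining $\mathbf U^my_{\mathfrak p}$ is nonzero. The result is given by (4.1), with the last condition replaced by $\operatorname{ord}(\det g/ac)=m$.

The support of $x^\flat_{\mathfrak p}$ is represented by the matrices $g=\operatorname{diag}(\varpi^k,1)$, for which

$$\gamma_\xi^{-1}g=\begin{pmatrix}\varpi^k&1-\xi\\-\varpi^k&\xi\end{pmatrix}.$$

The conditions become $k=-m$ and $\operatorname{ord}(1-\xi)\ge-m$. This gives the first formula.

The support of $x_{\mathfrak p}$ is represented by $g=\operatorname{diag}(a,1)\gamma_N$ with $a\in F_{\mathfrak p}^\times/(1+\mathfrak p^N)$. Here

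$$\gamma_\xi^{-1}g=\begin{pmatrix}a\varpi^N&a+1-\xi\\-a\varpi^N&\xi-a\end{pmatrix}.$$

The conditions become $\operatorname{ord}a=-N-m$ and $(\xi-1)/a\in1+\mathfrak p^N$. The unique contribution is $\kappa(a)=\kappa(\xi)$. ∎

For $0\ll\xi\ll1$, let $\operatorname{Diff}(\xi)$ be the set of finite places where $\eta_v((\xi-1)/\xi)=-1$. It has even cardinality, because $d$ is even. Let $\Xi$ be the set of $\xi$ with $\operatorname{Diff}(\xi)=\varnothing$, and let $\Xi_v$ be the set with $\operatorname{Diff}(\xi)=\{\mathfrak p,v\}$. Write $O^{\mathfrak p}(\xi)$ and $O^{\mathfrak pv}(\xi)$ for the products of the $O_u(\xi,1)$ away from the indicated places.

Define the finite sums

$$
\begin{aligned}
I_0&=\sum_{\xi\in\Xi,\ \operatorname{ord}_{\mathfrak p}\xi\ge-m}O^{\mathfrak p}(\xi),\\
I_{\mathfrak p}&=\sum_{\xi\in\Xi,\ \operatorname{ord}_{\mathfrak p}\xi\ge-m}\lambda_{\mathfrak p}(\xi(1-\xi))\,O^{\mathfrak p}(\xi),\\
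I_v&=\lambda(\varpi_v)\sum_{\xi\in\Xi_v}\big(\operatorname{ord}_v(\xi(1-\xi))+1\big)\,O^{\mathfrak pv}(\xi)\qquad(v\ne\mathfrak p\text{ inert}).
\end{aligned}
$$

**Proposition 4.3.** *Let $\lambda\in W^\sharp$ be integral, with $\lambda_{\mathfrak p}^0=-\mu$, and put $\chi=1+s\lambda$. Modulo $(p^j,s^2)$ we have, for some constant $a$,*

$$x^\flat(\mathbf U^m[y])=(1+as)I_0-\frac s2\Big(I_{\mathfrak p}+\sum_vI_v\Big).\tag{4.3}$$

*For $\chi=1$ we have, modulo $(p^j,s^3)$,*

$$x(\mathbf U^m[y])=\sum_{\xi\in\Xi,\ \operatorname{ord}_{\mathfrak p}\xi=-N-m}\kappa(\xi)\,O^{\mathfrak p}(\xi).\tag{4.4}$$

*Proof.* Suppose first that $v$ is split. The element $w_\xi=\operatorname{diag}(\xi(\xi-1),1)w$ satisfies $w_\xi\gamma_\xi\in\gamma_\xi Aw$. Substituting $g\mapsto w_\xi g\rho_v$ and using (3.3) gives $O_v(\xi,\chi)=\chi_v(\mathfrak c_v\xi(\xi-1))O_v(\xi,\chi^{-1})$. Therefore

$$O_v(\xi,\chi)=O_v(\xi,1)\Big(1+\frac s2\lambda_v\big(\mathfrak c_v\xi(1-\xi)\big)\Big).\tag{4.5}$$

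At a nonsplit place $v\ne\mathfrak p$ we use the Bruhat–Tits tree. The element $\gamma_\xi^{-1}$ sends the standard apartment to the geodesic from $-1$ to $(1-\xi)/\xi$.

Let $v$ be inert. The two geodesics are disjoint if $\xi\notin\mathcal O_v$. Otherwise they share a segment of length $r=\operatorname{ord}_v(\xi(1-\xi))$, starting at the base vertex, and

$$O_v(\xi,\chi)=\sum_{k=0}^r(-\chi(\varpi_v))^k.$$

For even $r$ this satisfies (4.5). For odd $r$, that is for $v\in\operatorname{Diff}(\xi)$, it equals $-\frac s2(r+1)\lambda(\varpi_v)$.

Let $v$ be ramified. Then $\chi_v=1$, and we sum over the vertices of the geodesic at distance one from the standard apartment. We obtain

$$\eta_v(-1)\,O_v(\xi,1)=\begin{cases}1+\eta_v((\xi-1)/\xi)&\operatorname{ord}\xi\ge0,\\1&\operatorname{ord}\xi=-1,\\0&\operatorname{ord}\xi<-1.\end{cases}\tag{4.6}$$

This vanishes when $v\in\operatorname{Diff}(\xi)$.

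Modulo $s^2$, only $\Xi$ and the $\Xi_v$ with $v$ inert can therefore contribute. On $\Xi_v$ we have $\operatorname{ord}_{\mathfrak p}\xi\ge0$, and we obtain $-\frac s2I_v$. On $\Xi$ we multiply the identities (4.5) and use $\sum_v\lambda_v(\xi(1-\xi))=0$. Lemma 4.2 then gives (4.3). The same local formulas at $\chi=1$ give (4.4). ∎

## 5. Heegner divisors and their local heights

We now identify the two sums of Proposition 4.3. The first is a global height, and the second is a product of two Abel–Jacobi images. In this section, congruences are modulo $p^{j-b}$, with $b$ independent of $j$.

### 5.1. The CM divisors

Embed $K$ in $B$, and put $G'=B^\times/F^\times$ and $T=K^\times/F^\times$, viewed as algebraic groups. Identify $G'(F_v)$ with $G(F_v)$ so that $T_v=A_v$ at split places. At nonsplit places, choose the identification so that $\mathcal O_{K_v}\subset M_2(\mathcal O_v)$.

Let $\mathbb B$ be the incoherent algebra obtained by making $B$ ramified at $\mathfrak p$. Let $X/F$ be its Shimura curve of level $\mathbb A_f^\times\mathbb B_{\mathfrak p}^\times U^{\mathfrak p}$, with Jacobian $J$. Since $\pi_{\mathfrak p}$ transfers to the trivial representation of $\mathbb B_{\mathfrak p}^\times$, the curve $E$ is a quotient of $J$. The Cerednik–Drinfeld theorem gives, over $F_{\mathfrak p}$,

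$$X^{\mathrm{an}}=G'(F)\backslash\big(\mathcal H_{\mathfrak p}\times G'(\mathbb A_f^{\mathfrak p})/U^{\mathfrak p}\big).$$

The CM points are the classes $[\tau,g]$, where $\tau\in K_{\mathfrak p}\smallsetminus F_{\mathfrak p}$ is a fixed point of $T$; see [YZZ, §8.3]. Replacing $\mathcal H_{\mathfrak p}$ by the tree gives a finite graph $\mathscr G$. The arithmetic groups act freely, because $U_{v_0}$ is torsion-free.

At split places, put $z_v=x_v$ with $\chi=1$, and $z'_v=y_v$. At nonsplit places $v\ne\mathfrak p$, let both be the characteristic function of $T_vU_v$. These functions include the factors $t^2$. Summing over $g\in T(F)\backslash G'(\mathbb A_f^{\mathfrak p})/U^{\mathfrak p}$, define

$$D=\sum_gz(g)\big([\tau,g]+[\bar\tau,g]\big),\qquad D'=\sum_gz'(g)\big([\tau,g]+[\bar\tau,g]\big).$$

Each is the trace to $F$ of a divisor defined over $K$. They have disjoint supports, by the choice at $v_0$. The divisor $D$ has coefficients in $\mathbb Z_p$ and depends on $n$ and $N$, whereas $D'$ is fixed.

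The representation $\pi$ does not occur in the functions on the vertices of $\mathscr G$, so $t$ kills all these functions. Consequently *both divisors have degree zero over every vertex*.

Write $B=K\oplus K\mathbf j$. For $\delta=\delta_1+\delta_2\mathbf j$, put $\xi(\delta)=\mathrm N(\delta_1)/\mathrm N(\delta)$. This invariant identifies the double cosets $T(F)\delta T(F)$ with $\delta_1\delta_2\ne0$ with the set $\Xi$. For the definite algebra ramified at $\mathfrak p$ and $v$, it identifies them with $\Xi_v$.

**Lemma 5.1.** *For $v\ne\mathfrak p$ and $\delta\in G'(F_v)$ with invariant $\xi\ne0,1$,*

$$\sum_{g\in G'(F_v)/U_v}z_v(g)\,z'_v(\delta^{-1}g)=\eta_v(-1)\,O_v(\xi,1).$$

*Proof.* At split places the two sums are the same. At an inert place, $\delta$ moves the vertex fixed by $T_v$ through the distance $\max(0,-\operatorname{ord}\xi)$. Both sides are therefore $\mathbf 1_{\mathcal O_v}(\xi)$.

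A ramified place has odd residue characteristic, and $z_v$ is supported on the two ends of the edge stabilized by $T_v$. Taking $\mathbf j^2=1$, the Iwahori order of this edge is $\mathcal O_{K_v}+\mathcal O_{K_v}\mathbf j$. It follows that $\delta$ moves the edge through the gallery distance $\max(0,-\operatorname{ord}\xi)$. The number of common vertices is given by (4.6). ∎

The signs have product $(-1)^d=1$, so they disappear globally.

### 5.2. The complex Gross–Zagier formula

We use the formula of [YZZ], in the explicit form of [CST, Theorem 1.5]. Consider the Shimura curve attached to $\mathbb B$ at the minimal level for $\pi$, taken modulo the centre. Weight the CM points of conductor one by the inverse orders of their stabilizers. Then the $\pi$-part of their Galois orbit over $K$ has Néron–Tate height $c_KL'(E/K,1)$ over $K$.

Suppose that $L'(E,1)\ne0$. Then $E(K)\otimes\mathbb Q=E(F)\otimes\mathbb Q$ is a line, and we choose a point $P$ spanning it as in Section 2.2. Let $D^\circ$ be the divisor obtained from $D$ by using $x_v^\circ$ at $Q_n$ and at the good primes above $p$. Passing to the quotient by $\mathbb B_{\mathfrak p}^\times$ doubles the height. Taking both traces to $F$ and computing over $F$ doubles it again. Thus

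$$\hat h(D^\circ,D')=4\,t(\pi)^4\beta\,c_KL'(E,1)L(E,\eta,1)=-2c^\sharp L'(E,1)/\Omega.$$

After multiplying $t$ by an integer, we can write $[D']=f^\vee(P)$ with $f\in\operatorname{Hom}(J,E)$, and $f(D)=c_nP$ with $c_n\in\mathbb Z_p$. By local multiplicity one and the calculation in Lemma 3.1, the class of $D$ is $e^+\prod_{\mathfrak q\in Q_n}(a_{\mathfrak q}-2)$ times the class of $D^\circ$. Hence

$$-\tfrac12\lim_nc_n=c^\sharp\,\mathsf L,\qquad\text{where}\quad\mathsf L=e_Qe^+\frac{L'(E,1)}{\Omega\,\hat h(P)}.\tag{5.1}$$

If $L'(E,1)=0$, the Gross–Zagier formula shows that $[D']$ is torsion, so we may assume $[D']=0$. In that case we take $f=0$, $P=0$ and $c_n=\mathsf L=0$. The arguments below apply with these values.

### 5.3. The first derivative

**Proposition 5.2.** *We have $I_0=0$. For $n$, $N$ and $m$ sufficiently large,*

$$I_{\mathfrak p}+\sum_vI_v\equiv c_n\,h_\lambda(P).$$

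*Proof.* By Lemma 5.1, $I_0$ counts pairs of CM points of $D$ and $D'$ whose vertices are at distance at most $m$. It vanishes because the degrees over the vertices vanish.

The extension of $J$ attached to $D'$ is the pullback of $\mathcal E$ by $f$. Thus a divisor prime to $D'$, of degree zero on each geometric component, defines a point of $\mathcal E$, compatibly with traces. Let $g_D\in\mathcal E(F)\otimes\mathbb Z_p$ be the point defined by $D$. It lies above $c_nP$, so

$$c_nh_\lambda(P)=\sum_v\lambda_v(\sigma_{F_v}(g_D)).$$

At a good place where $\lambda$ is unramified, the local term is $\lambda(\varpi_v)(D\cdot D')_v$. The special places and those in $S\smallsetminus\{\mathfrak p\}$ contribute nothing, since $\lambda_v=0$ there. We treat the remaining places in four steps.

*(a) Inert places $v\ne\mathfrak p$.* CM points have supersingular reduction at $v$. Pairs with the same reduction are indexed by double cosets for the definite algebra ramified at $\mathfrak p$ and $v$. Gross's formula gives the multiplicity $\frac12(\operatorname{ord}_v(1-\xi)+1)$ when $\operatorname{ord}_v(1-\xi)>0$, and zero otherwise; see [YZZ, §8.2].

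The conjugate half of $D'$ is defined by the function $g\mapsto z'(\mathbf jg)$, which replaces $\xi$ by $1-\xi$. The two halves of $D$ contribute equally. Lemma 5.1 therefore shows that the local term is $I_v$.

*(b) Split places of good reduction.* CM points have ordinary reduction at $v$. Two of them can have the same reduction only if their coordinates away from $v$ lie in the same $T(F)$-orbit [YZZ, §8.4]. The choice at $v_0$ excludes this. The local term is thus zero if $\lambda_v$ is unramified.

It remains to consider $v\in Q_n$ and $v\mid p$. Over $F_v$, the divisor $D$ is a combination of traces of divisors $t^2a$, where $a$ is a CM point with residue field $L$. Each $t^2a$ defines a point of $\mathcal E(\mathcal O_L)$.

The stabilizer of $a$ in $T_v$ is $1+v^k$, with $k=1$ for $v\in Q_n$ and $k\ge N-1$ for $v\mid p$. By Shimura reciprocity and the torsion-freeness of $U_{v_0}$, the norms of the units of $L$ form the group $1+v^k$. For $v\in Q_n$, it follows that $\lambda_v$ kills $\sigma_{F_v}(g_D)$.

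For $v\mid p$, choose a totally ramified Lubin–Tate extension $L_1/F_v$ with the same group of unit norms. Since $LL_1/L$ is unramified, Lang's theorem shows that the norm $\mathcal E(\mathcal O_{LL_1})\to\mathcal E(\mathcal O_L)$ is onto. The trace of our point is therefore a norm from $\mathcal E(\mathcal O_{L_1})$.

Multiplication by the fixed integer $|E(k_v)|$ carries $\mathcal E(\mathcal O_{L_1})$ into the domain of $\sigma_{L_1}$. A fixed power of $\sigma_{F_v}(g_D)$ thus lies in $1+v^{N-1}$, and the local term is congruent to zero.

*(c) Bad places $v\nmid p$.* These split in $K$, say $v=\mathfrak v\bar{\mathfrak v}$. Apply Lemma 2.1(2) to $K$, with $\varphi=\operatorname{ord}_{\mathfrak v}$, and subtract the conjugate character. We obtain a ring class character of conductor dividing $\prod_{\mathfrak q\in Q_n}\mathfrak q$, whose value at $\mathfrak v$ has order tending to infinity with $n$.

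This character is trivial on the stabilizer of every CM point used to define $D$. For large $n$, the residue degrees above $v$ of their fields of definition are therefore divisible by $p^j$. Since $\sigma$ commutes with norms, so is the valuation of $\sigma_{F_v}(g_D)$. As $\lambda_v$ is unramified, the local term vanishes.

*(d) The place $\mathfrak p$.* Let $\Theta$ be the Manin–Drinfeld theta function whose divisor is the preimage of $D'$ [MD, vdP]. Its automorphy factors are units, because $D'$ has degree zero over each vertex.

The splitting $\sigma_{F_{\mathfrak p}}$ is computed by the theta function on the Tate curve whose automorphy factor is a unit. Pulling it back gives another function with the divisor of $\Theta$ and with unit automorphy factors. The quotient of the two functions is invertible. Its harmonic cochain pairs to zero with every cycle of $\mathscr G$, so the quotient is constant on each component.

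Thus $\sigma_{F_{\mathfrak p}}(g_D)$ is the value of $\Theta$ on a lift of $D$ having degree zero over each vertex. This value is a product of cross-ratios, indexed by pairs of vertices modulo the arithmetic group. The factor for a pair at distance $k$ lies in $1+\mathfrak p^k$, so we may discard distances greater than $m$. For $\tau'=\delta\tau$ and $\xi=\xi(\delta)$, we have

$$\xi=-\frac{\mathrm N(\tau-\bar\tau')}{(\tau-\bar\tau)(\tau'-\bar\tau')},\qquad1-\xi=\frac{\mathrm N(\tau-\tau')}{(\tau-\bar\tau)(\tau'-\bar\tau')}.\tag{5.2}$$

The denominators cancel in the product, because the degrees over the vertices vanish. The truncated product is therefore $\prod(\xi(1-\xi))^{O^{\mathfrak p}(\xi)}$, and its image under $\lambda_{\mathfrak p}$ is $I_{\mathfrak p}$. ∎

### 5.4. The second derivative

**Proposition 5.3.** *For $m$ sufficiently large, the sum (4.4) is congruent to*

$$-\frac{c_n}2\cdot\frac{\mu(u_{\mathfrak p})^2}{\operatorname{ord}q_{\mathfrak p}}\,s^2.$$

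*Proof.* Write $K_{\mathfrak p}=F_{\mathfrak p}(\sqrt\Delta)$ with $\Delta$ a unit. Attach to a quadratic point $\tau$ the binary form

$$Q_\tau(\zeta)=\sqrt\Delta\,(\zeta-\tau)(\zeta-\bar\tau)/(\tau-\bar\tau).$$

Suppose that the preimage of $D$ over a vertex $\mathbf v$ of the tree is $\sum n_i((\tau_i)+(\bar\tau_i))$. For an end $\zeta\in\mathbb P^1(F_{\mathfrak p})$, put

$$\Psi_D(\mathbf v,\zeta)=\sum_in_i\,\mu(Q_{\tau_i}(\zeta)).$$

Since $\sum n_i=0$, this is independent of the coordinate. It defines a function on the infinite nonbacktracking paths in $\mathscr G$. Modulo $p^j$, it depends only on the first $N$ edges.

Consider vertices $\mathbf v,\mathbf v'$ at distance $N+m$. Extend the path between them to a geodesic, with the end $\infty$ beyond $\mathbf v$ and the end $0$ beyond $\mathbf v'$. For $\tau$ over $\mathbf v$ and $\tau'$ over $\mathbf v'$, formula (5.2) gives

$$\xi\in-\Delta^{-1}Q_\tau(0)\,Q_{\tau'}(\infty)\,(1+\mathfrak p^{N+m}).$$

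The sum of $\kappa(\xi)$ over the points above these vertices thus factors into two sums, each with zero constant term. Hence (4.4) equals

$$s^2\sum_\gamma\Psi_D(\gamma)\,\Psi_{D'}(\bar\gamma),$$

where $\gamma$ runs over the nonbacktracking paths of length $N+m$ in $\mathscr G$, and $\bar\gamma$ is the reverse path.

Let $\mathbf V$ be the operator which sums a function on paths over the ways of adding one edge at the beginning. Modulo $p^j$, the function $\mathbf V^N\Psi_D$ depends only on the first edge. The construction is Hecke-equivariant, and $D$ is $t$ times a divisor of degree zero over each vertex. Therefore $\mathbf V^N\Psi_D$ is congruent to a $\pi$-isotypic function $\nu$ on oriented edges.

Since $\pi_{\mathfrak p}$ is Steinberg, $\nu$ is a harmonic cochain, and $\mathbf V\nu=\nu$. Define $\nu'$ in the same way from $D'$. Cutting each path at a middle edge, we obtain

$$\sum_\gamma\Psi_D(\gamma)\Psi_{D'}(\bar\gamma)\equiv\sum_{\mathbf e}\nu(\mathbf e)\nu'(\bar{\mathbf e})=-2(\nu,\nu').$$

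Here $(\ ,\ )$ is the monodromy pairing, given by a sum over unoriented edges.

A harmonic cochain $\theta$ defines a $\mathbf V$-invariant measure on paths, which assigns to the paths beginning with $\mathbf e_1,\dots,\mathbf e_k$ the mass $\theta(\mathbf e_k)$. By the Manin–Drinfeld description of the Abel–Jacobi map as a multiplicative integral,

$$2(\nu,\theta)\equiv\int\Psi_D\,d\theta=\mu(\widetilde D(\theta)).$$

Here $\widetilde D$ is the unit-valued lift of $[D]$ to the torus uniformizing $J$, whose characters are the harmonic cochains. The same identity holds for $D'$.

Let $\theta_0$ be the character of this torus induced by $f$. Since $f(D)=c_nP$ and $[D']=f^\vee(P)$, we have

$$\mu(\widetilde D(\theta_0))=c_n\mu(u_{\mathfrak p}),\qquad\mu(\widetilde D'(\theta))=\frac{(\theta_0,\theta)}{\operatorname{ord}q_{\mathfrak p}}\,\mu(u_{\mathfrak p}).$$

It follows that

$$-2(\nu,\nu')\equiv-\frac{(\theta_0,\nu)}{\operatorname{ord}q_{\mathfrak p}}\,\mu(u_{\mathfrak p})\equiv-\frac{c_n}2\cdot\frac{\mu(u_{\mathfrak p})^2}{\operatorname{ord}q_{\mathfrak p}}.$$

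This proves the proposition. ∎

## 6. The exceptional zero formula

We first combine the two derivatives under the assumptions of Section 4. Quadratic base change then removes those assumptions.

### 6.1. The formula at one prime

**Proposition 6.1.** *Let $\lambda\in W^\sharp$ be sufficiently divisible by $p$, and take $\mu=-\lambda^0_{\mathfrak p}$. Then*

$$\mathcal L^\flat(\Phi^\sharp;s,s\lambda)=c^\sharp\mathsf L\,h_\lambda(P)\,s+O(s^2),\qquad\mathcal L^\sharp(s,0)=c^\sharp\mathsf L\,\frac{\lambda_{\mathfrak p}(u_{\mathfrak p})^2}{\operatorname{ord}q_{\mathfrak p}}\,s^2.$$

*Consequently, on $W^\sharp$,*

$$\ell_{\mathfrak p}(\lambda)H(\lambda)+C_{\mathfrak p}(\lambda)=\mathsf L\Big(\ell_{\mathfrak p}(\lambda)h_\lambda(P)-\frac{\lambda_{\mathfrak p}(u_{\mathfrak p})^2}{\operatorname{ord}q_{\mathfrak p}}\Big).\tag{6.1}$$

*Proof.* Combine Propositions 4.3, 5.2 and 5.3, let $j\to\infty$, and use (5.1). This gives the first two identities.

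By the second identity and Proposition 4.1, the series $\mathcal L^\sharp$ has no terms of total degree less than two. The sign in its functional equation is $(-1)^d\prod_{v\ne\mathfrak p}\varepsilon_v=-\varepsilon(E)=1$. Its quadratic term is therefore even in the character variable, so it contains no mixed term. On the line $(s,s\lambda)$, the coefficient of $s^2$ is thus

$$c^\sharp\Big(\ell_{\mathfrak p}(\lambda)H(\lambda)+C_{\mathfrak p}(\lambda)+\mathsf L\,\frac{\lambda_{\mathfrak p}(u_{\mathfrak p})^2}{\operatorname{ord}q_{\mathfrak p}}\Big).$$

On this line $\kappa\chi_{\mathfrak p}$ is unramified, and $1-(\kappa\chi)(\varpi)^{-1}=\ell_{\mathfrak p}(\lambda)s+O(s^2)$. By Lemma 3.3, the same coefficient is $c^\sharp\mathsf L\,\ell_{\mathfrak p}(\lambda)h_\lambda(P)$. Dividing by $c^\sharp$ proves (6.1) for our $\lambda$, and homogeneity gives it on all of $W^\sharp$. ∎

### 6.2. Several primes and base change

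**Theorem 6.2.** *Let $E/F$ be as in Theorem A. For suitable $M$ and $\Sigma$,*

$$\mathcal L(\lambda)=\mathsf L\cdot\operatorname{Reg}_\lambda(P)+O(\lambda^{e+2})\qquad(\lambda\in W).$$

*Proof.* Suppose first that $d$ is even and that all multiplicative primes above $p$ are split. For each $\mathfrak p\in S$, choose two pairs $(K,v_0)$ as in Section 4.1, with disjoint sets of special places. This is possible because [FH] allows us to prescribe further split places. Let $M$ contain all these fields, and let $\Sigma$ contain all the special places.

By (2.1), each of the resulting spaces $W^\sharp$ maps onto $\operatorname{Hom}(F_{\mathfrak p}^\times,\mathbb Q_p)$, and together they span $W$. Restricting (6.1) to $\ell_{\mathfrak p}=0$ gives

$$C_{\mathfrak p}(\lambda)=-\mathsf L\,\lambda_{\mathfrak p}(u_{\mathfrak p})^2/\operatorname{ord}q_{\mathfrak p}.$$

It then gives $H(\lambda)=\mathsf L\,h_\lambda(P)$ on each $W^\sharp$, and so on $W$ by linearity. Substitution in (3.4) proves the theorem in this case. The argument remains valid for any larger $M$ and $\Sigma$.

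In general, let $F'/F$ be a totally real quadratic extension in which an odd number of multiplicative primes above $p$ are inert, and all other primes dividing $p\mathfrak N$ split. Then $\varepsilon(E/F')=-1$. By [FH], we may assume that the corresponding twist $E'$ satisfies $L(E',1)\ne0$.

A first extension of this kind makes the degree even and produces a split multiplicative prime above $p$. If nonsplit multiplicative primes above $p$ remain, make all of them inert in a second extension. If their number is even, make one split multiplicative prime inert as well. We have then reached the case already treated. Choose $M$ and $\Sigma$ to contain all the fields and places involved. It remains to descend through one extension $F'/F$.

The primes of $Q_n$ split in $F'$. Choose $\Omega_{E/F'}=\Omega_E\Omega_{E'}$. Lemma 3.1 and the Hasse–Davenport relation give

$$\mathcal L_{E/F'}(\lambda\circ\mathrm N)=(1+O(\lambda))\,\mathcal L_E(\lambda)\,\mathcal L_{E'}(\lambda).\tag{6.2}$$

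The expression $e_Qe^+\prod\ell_{\mathfrak p}$ for $E/F'$, evaluated at $\lambda\circ\mathrm N$, is the product of those for $E$ and $E'$. At an inert multiplicative prime $v$, this holds because the form $\ell$ over $F'$ restricts to $2\ell_v$, while the nonsplit twist has $e_v(1)=2$.

On passing to $F'$, both $\hat h(P)$ and the parenthesis in the definition of $\operatorname{Reg}_\lambda(P)$ double. A prime at which $E/F$ is nonsplit multiplicative adds nothing to the parenthesis, since the Tate parameter of $P$ has norm one there. Finally, $L'(E/F',1)=L'(E,1)L(E',1)$.

By Proposition 3.4 and (2.1), the leading term of $\mathcal L_{E'}$ is a nonzero polynomial on $W$. Cancelling it in (6.2) gives the theorem for $E/F$. ∎

*Proof of Theorem A.* Restrict Theorem 6.2 to $W_0$, and use (3.2) to cancel $e_Q$. ∎

*Proof of Corollary B.* By (3.3), the functional equation of $L_p(E,\lambda)$ has sign $(-1)^e\varepsilon(E)$. An order of vanishing equal to $e+1$ therefore forces $\varepsilon(E)=-1$. Theorem A gives $L'(E,1)\ne0$, and [Zha01, Theorem A] gives the remaining assertions. ∎
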